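\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\dbar}{\bar\partial}

\begin{document}
\title{Connecting K3-fibred Calabi--Yau threefolds by conifold transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Reid's fantasy for Calabi--Yau threefolds fibred in K3 surfaces with at worst rational double points. Each of them is joined to the quintic by deformations, flops and conifold transitions. Many worse fibres are also allowed. The proof rests on an $h$-principle for the period maps of non-K\"ahler K3 fibrations.
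\end{abstract}
\maketitle

\section{Introduction}
In this paper a Calabi--Yau threefold is a compact connected complex threefold with trivial canonical bundle and $H^1(\OO)=0$. It need not be K\"ahler. A \emph{conifold transition} contracts disjoint $(-1,-1)$-curves to nodes and then smooths the result. A \emph{flop} passes between two small resolutions of the same threefold. We write $X\sim X'$ if $X$ and $X'$ are joined, through Calabi--Yau threefolds, by finitely many deformations, flops and conifold transitions in either direction. Reid's fantasy \cite{Re}, in the form usually quoted, predicts that all simply connected projective Calabi--Yau threefolds are equivalent in this sense. Gross \cite{Gr} proposed a variant which stays projective and allows arbitrary contractions.

The evidence so far comes from threefolds given by equations. Green and H\"ubsch \cite{GH} connected the complete intersections in products of projective spaces by conifold transitions (see \cite{Wa} for a complete proof). Toric hypersurfaces and Weierstrass models have been connected by more general transitions, which contract divisors (see \cite{CGGK,AGNT}). G.~and M.~Kapustka joined determinantal threefolds to the web by a cascade of unprojections \cite{KK} (see also \cite{Ka}), and suggested trying to connect all families.

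Our aim is to prove the conjecture for a class defined by geometry alone, using no divisorial contractions. A \emph{K3 fibration} is a holomorphic map $X\to\PP^1$ from a smooth compact threefold whose general fibre is a K3 surface. It is \emph{Lefschetz} if each singular fibre has one node and no other singularity. Let $X_\Delta\to\Delta$ be the germ of the fibration along a singular fibre. We call this fibre \emph{tame} if, after contracting some disjoint $(-1,-1)$-curves in it (possibly none), the germ has a one-parameter deformation over $\Delta$ whose general member is smooth and has fibres with at worst rational double points.

\begin{theo}\label{main}
Let $X$ be a Calabi--Yau threefold with a non-isotrivial K3 fibration whose singular fibres are tame. Then $X$ is equivalent to a smooth quintic in $\PP^4$. In particular, this holds whenever $X$ has a K3 fibration whose fibres have at worst rational double points.
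\end{theo}

There is no condition on the degree or the Picard lattice of the fibres, nor on the Hodge numbers of $X$. By the construction of Clemens and Friedman \cite{Cl,F2}, all these threefolds are then also equivalent to connected sums of copies of $S^3\times S^3$, as Reid predicted. Tame fibres may be reducible or badly singular (see Section \ref{examples}). We do not treat arbitrary singular fibres. Our chains pass through non-K\"ahler threefolds, so they say nothing about the projective variant.

Let us describe the proof. We replace a fibration by its period map $\omega$, using Table \ref{dict}.
\begin{table}[h]
\caption{The dictionary}\label{dict}
\begin{tabular}{|c|c|}\hline
K3 fibration & period map $\omega$\\ \hline
nodal fibre & branch point with reflection monodromy\\ \hline
trivial canonical bundle & degree $2$\\ \hline
$(-1,-1)$-curve of class $\delta$ in a fibre & simple zero of $\omega\cdot\delta$\\ \hline
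conifold transition & $\omega\cdot\delta=t$ becomes $\sqrt{t^2-\eta}$\\ \hline
flop in a fibre & no change\\ \hline
\end{tabular}
\end{table}
Seen from a distance, a conifold transition adds to $\omega$ a simple pole with residue along $\delta$. The available classes $\delta$ are so plentiful that many small transitions can imitate any smooth right hand side in the equation $\dbar\omega=0$. A smooth homotopy of period maps can therefore be followed by a chain of transitions (Theorem \ref{hprinciple}). What remains is a question about words in reflections, which is settled in the Appendix.

Several ideas are borrowed. Clemens \cite{Cl} used K3 surfaces to produce infinitely many rigid curves. Graber, Harris and Starr \cite{GHS} add pairs of branch points to make a curve flexible, and Auroux \cite{Au} classifies Lefschetz fibrations after stabilisation. Cancelling an error term by many small bubbles goes back to Taubes \cite{Ta} and Donaldson \cite{Do}. For maps of curves, and for cancellation on a fine grid, see \cite{Go,St}. The new point is that the bubbles here are conifold transitions, and that their integral classes can be exchanged along a path (Proposition \ref{class}).

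\section{Period curves}
Let $\Lambda$ be the K3 lattice. A \emph{root} is a vector $\delta$ with $\delta^2=-2$, and $s_\delta$ is its reflection. Let $\Gamma\subset O(\Lambda)$ be the subgroup preserving the orientation of positive $3$-planes. It is generated by the $s_\delta$, is transitive on roots and on primitive isotropic vectors, and acts irreducibly on $\Lambda_\CC$. All markings will respect this orientation. Put
$$\Omega=\{[x]: x^2=0,\ x\cdot\bar x>0\}\subset Q=\{x^2=0\}\subset\PP(\Lambda_\CC).$$
Both $\Omega$ and $\Omega\cap\delta^\perp$ are homotopy equivalent to a twistor conic. We use freely the Torelli theorem, the surjectivity of the period map and the description of the K\"ahler cone as a chamber \cite{Hu}. The Kuranishi space of a K3 surface with rational double points is the quotient of an open subset of $\Omega$ by the Weyl group of the contracted curves \cite{BW}.

For $0\ne d\in\Lambda_\CC$, let $\pi_d\colon Q\dashrightarrow P_d=\PP(\Lambda_\CC/\CC d)$ be the projection from $d$. It is a local isomorphism outside $d^\perp$. If $d^2=0$ it is birational. If $d$ is proportional to a root $\delta$, it is the quotient by $s_\delta$, branched along the zero locus of
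$$q_d(w)=(w\cdot d)^2-d^2w^2 .$$

A \emph{period curve} consists of a finite set $S\subset\PP^1$, a local system on $\PP^1\setminus S$ with fibre $\Lambda$ and group $\Gamma$, and a holomorphic section $\omega$ of the associated $\Omega$-bundle. At each $a\in S$ we require a root $\delta$ with the following properties. The local monodromy lies in $\{1,s_\delta\}$, the map $\pi_\delta\circ\omega$ extends holomorphically to $a$ with values in $\pi_\delta(\Omega)$, and $q_\delta$ vanishes there to order $1$ or $2$.

The curve is \emph{Lefschetz} if all the orders are $1$. A point of order $2$ has trivial monodromy. By forgetting such points we attach a Lefschetz curve to every period curve. The curve is \emph{full} if its monodromy group is $\Gamma$. In that case $\omega\cdot d\not\equiv0$ for all $d\neq0$, since the values of a branch of $\omega$ span an invariant subspace.

The \emph{degree} of $\omega$ is that of the pull-back of $\OO(-1)$, taken from $P_\delta$ near $S$. For a Lefschetz fibration $f\colon X\to\PP^1$ this bundle is $f_*K_{X/\PP^1}$. So $X$ is Calabi--Yau exactly when the degree is $2$.

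In a holomorphic family of period curves, the maps to $\Omega$ and to the $P_\delta$ vary holomorphically. Thus a point of order $2$ may split into two points of order $1$. Suppose that a family of full period curves over a connected complex manifold has a Lefschetz member. We then declare the Lefschetz curves attached to all its members to be equivalent, and we denote by $\approx$ the equivalence relation so generated. It preserves the degree.

\begin{propo}\label{real}
A full Lefschetz period curve $\omega$ comes from a Lefschetz K3 fibration $X_\omega$, unique up to flops. If $\omega\approx\omega'$ and the degree is $2$, then $X_\omega\sim X_{\omega'}$.
\end{propo}
\begin{proof}
Near $t\notin S$, pull back the Kuranishi family of a marked K3 surface with period $\omega(t)$. Near $a\in S$, choose a chamber having $\delta^\perp$ as a wall, contract the curve of class $\pm\delta$, and pull back the Kuranishi family of the nodal surface. The total space has local equation $x^2+y^2+z^2=q_\delta(t)$.

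Consider two such local families, with continuously varying K\"ahler classes $\kappa,\kappa'$ on the fibres (near $S$, use simultaneous resolutions over a double cover). Their fibres over $t$ are uniquely isomorphic as marked surfaces, unless some root orthogonal to $\omega(t)$ separates $\kappa$ from $\kappa'$. For $t$ in a compact set there are finitely many such roots, since each is orthogonal to a member of a compact family of positive $3$-planes. None of them is identically orthogonal to $\omega$. So the two families are canonically isomorphic outside a discrete set. Gluing along the edges of a fine triangulation avoiding these sets, we obtain $X_\omega$.

At an exceptional point, join the two chambers by a general segment, taken inside $\delta^\perp$ if the fibre is nodal. A class on a wall is orthogonal to a finite root system $R$. The families on the two sides of the wall both contract to the pull-back of the Kuranishi family over $\Omega/W(R)$. These contractions are small, because no root stays orthogonal to $\omega$. Hence crossing a wall is a flop.

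The construction also applies when there are points of order $2$. It then gives a nodal threefold, with $X_\omega$ as a small resolution. The same Kuranishi families and gluings serve for all nearby period curves, so a holomorphic family of curves gives locally a flat family of threefolds. The Lefschetz members form the complement of a proper analytic subset of the base, which is connected and dense. Their threefolds are therefore joined by deformations and flops. Any other member is joined to them by a conifold transition.
\end{proof}

\begin{lemm}\label{dense}
Let $M$ be an even lattice of signature $(3,19)$ or $(2,18)$ containing a unimodular hyperbolic plane. Every isotropic line of $M_\RR$ is a limit of rational isotropic lines, and also of lines spanned by roots.
\end{lemm}
\begin{proof}
Every $O(M)$-orbit of real isotropic lines is dense, because a lattice acts minimally on a flag manifold \cite[Lemma~8.5]{Mo}. Let $x,y$ be a standard basis of the hyperbolic plane and let $v$ be orthogonal to it. The vector $v+x-(1+v^2/2)y$ is a root. Its line tends to $\RR y$ as $v$ runs through the multiples of a non-isotropic vector. The set of such limits is closed and invariant.
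\end{proof}

We shall regard period maps as sections of holomorphic submersions $\UU\to\PP^1$ with $20$-dimensional fibres. Only a neighbourhood of the section will matter. Call a section \emph{free} if its normal bundle $E$ satisfies $H^1(E(-1))=0$. By Kodaira's theorem \cite{Ko}, the nearby sections then form a complex manifold, and these manifolds form a smooth family when $\UU$ is deformed. The evaluation maps are submersions. By Sard's theorem, a general nearby section is therefore transverse to a given reduced hypersurface and avoids a given subset of codimension $2$.

Suppose that over a disc $D$ we have $\UU=D\times\Omega$, and that the section $\omega$ is not constant there. Put
$$\mathcal N=\{(t,[\nu]): t\in D,\ \nu\in\Lambda_\RR,\ \nu^2=\omega(t)\cdot\nu=0\}.$$
On a dense open subset of $\mathcal N$ the zero of $\omega\cdot\nu$ at $t$ is simple. If $\omega\cdot d$ has a simple zero at $t$, with $d$ real, we may \emph{modify $\UU$ at $(t,d)$}. This means replacing $\Omega$ by $P_d$ over a small disc about $t$, gluing by $\pi_d$.

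\begin{lemm}\label{free}
Let $\mathcal A$ be a set of such pairs $(t,[d])$ whose closure contains a nonempty open subset of $\mathcal N$. Then finitely many modifications at members of $\mathcal A$, over distinct points, make the section free. Further modifications keep it free.
\end{lemm}
\begin{proof}
The Jacobian of $\pi_d$ vanishes simply along $d^\perp$, with kernel spanned by $d\in\omega^\perp/\omega$. So a modification allows sections of $E$ a simple pole at $t$ in the direction $d$. It replaces $H^1(E(-1))^\vee=H^0(E^\vee(-1))$ by the subspace of those $\psi$ with $\psi(t)(d)=0$. An open piece of the real isotropic cone in $\omega(t)^\perp$ spans the tangent space. Hence a nonzero $\psi$ cannot vanish at all the members of $\mathcal A$ lying over the complement of a finite set. We conclude by induction on the dimension.
\end{proof}

\section{Adding nodal fibres}
The basic example is a $(-2)$-curve of class $\delta$ in a smooth fibre, with $\omega\cdot\delta=t$. Its normal bundle in the threefold is $\OO(-1)^{\oplus2}$. Contracting it gives the node $x^2+y^2+z^2=t^2$. The smoothing $x^2+y^2+z^2=t^2-\eta$ has two new nodal fibres, with monodromies $(s_\delta,s_\delta)$. We now globalise this.

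\begin{propo}\label{first}
Let $X$ be a Calabi--Yau threefold with a non-isotrivial K3 fibration. Suppose given, for each singular fibre, a contraction of disjoint $(-1,-1)$-curves in it and a one-parameter deformation of the contracted germ with smooth general member. Both may be trivial. Then for every large $m$ there is a K3-fibred $X_m\sim X$ whose singular fibres are those of the general members, together with $m$ pairs of nodal fibres with monodromies $(s_\delta,s_\delta)$. The new reflections include a generating set of $\Gamma$ independent of $m$.
\end{propo}
\begin{proof}
\emph{Charts.} Let $F$ be a singular fibre after the contraction, and let $B$ be its reduced Kuranishi space \cite{Gra}. The given deformation is induced by a map $a(t,\varepsilon)$ to $B$. By openness of versality \cite{Bi}, for small $t\ne0$ the space $B$ is smooth at $a(t,0)$ and the period map is a submersion there. Choose a function $u$ on $B$ which vanishes at all singular surfaces and has $u(a(t,0))\not\equiv0$.

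The tangent sheaf of $B$ is coherent. So there are vector fields $\zeta_1,\dots,\zeta_{20}$ on $B$ whose images under the period map are independent at $a(t,0)$ for small $t\neq0$. Pull back the Kuranishi family by
$$(t,\varepsilon,v)\longmapsto \exp(v_1u^2\zeta_1)\cdots\exp(v_{20}u^2\zeta_{20})\,a(t,\varepsilon).$$
These flows are the identity modulo $u^2$. Hence substituting a small holomorphic function $v=v(t)$ changes neither the singular fibres nor their first order neighbourhoods. In particular the total space stays smooth for $\varepsilon\ne0$.

Over an annulus this chart is locally a universal family of K3 surfaces. It therefore glues to the Kuranishi families of the smooth fibres of $X$. We obtain submersions $\UU_\varepsilon\to\PP^1$ carrying families of surfaces, and a section of $\UU_0$ inducing the contraction of $X$.

\emph{Curves.} Take a disc $D$ of smooth fibres on which $\omega$ is an immersion, with continuously varying K\"ahler classes $\kappa_t$. Let $N\subset\Lambda$ be the sublattice orthogonal to all $\omega(t)$. Fix $t_0\in D$. The space $N^\perp_\CC$ contains the independent vectors $\omega$, $\bar\omega$, $d\omega/dt$, so it contains a nonzero real $(1,1)$-class on $X_{t_0}$. Move a general K\"ahler class $\kappa$ along this direction until it reaches a nonzero vector $\nu$ on the boundary of the positive cone.

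For some $c>0$, every effective root $r\in N$ satisfies $\nu\cdot r=\kappa\cdot r\ge c\|r\|$. Perturb $(t_0,[\nu])$ in $\mathcal N$ and shrink $D$. We get an open cone $O\ni\nu$ in $\Lambda_\RR$ such that every $d\in O$ is positive on these roots and on all $\kappa_t$, and $\omega\cdot d$ has a single, simple zero $t(d)\in D$.

Let $\delta\in O$ be a root and put $t=t(\delta)$. The class $\kappa_t+\frac12(\kappa_t\cdot\delta)\delta$ lies in $\delta^\perp$ and in the positive cone, and it is positive on the effective roots of $N$. A general segment from $\kappa_t$ to a nearby point of $\delta^\perp$ crosses finitely many walls, none defined by a root of $N$. Each crossing is the flop of a $(-2)$-curve in $X_t$ \cite{BR}. After these flops $\delta$ is the class of a curve as in the basic example. Contracting that curve modifies $\UU_\varepsilon$ at $(t,\delta)$, and the modified space still carries a family of surfaces.

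\emph{Generators.} By Lemma \ref{dense}, $O$ contains a primitive isotropic vector $y$. Its stabiliser $\Gamma_y$ is generated by the reflections in finitely many roots $r_i\in y^\perp$ (see the proof of Lemma \ref{reduce}). After conjugating them by a general element of $\Gamma_y$, we have $r_i\cdot\omega(t(y))\ne0$.

For $0\ll n_1\ll n_2\ll\cdots$, the roots $r_i+n_iy$ and $r_i+(n_i+1)y$ lie in $O$. Their zeros are distinct and different from $t(y)$, and their reflections generate $\Gamma_y$. Add a root with product $\pm1$ with $y$ and direction still closer to $y$, as in the proof of Lemma \ref{dense}. Its reflection is conjugate under $\Gamma_y$ to $s_{x-y}$, for every isotropic $x$ with $x\cdot y=1$. By the connectedness in Lemma \ref{complex}, the chosen reflections generate $\Gamma$.

\emph{Smoothing.} By Lemmas \ref{dense} and \ref{free}, we can add more roots of $O$, with distinct zeros, so that the section becomes free and the total number is any large $m$. Make the flops and contractions, and call the resulting nodal threefold $Y$. The nearby sections of the $\UU_\varepsilon$ give a flat deformation of $Y$ over a complex manifold. Outside a proper analytic subset we have $\varepsilon\neq0$, and each $q_\delta$ has two simple zeros. Such a member $X_m$ is smooth and has the stated fibres. It is Calabi--Yau because $K_Y$ is trivial and $H^1(\OO_Y)=0$.
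\end{proof}

\section{Curves with poles}
A root cannot vary continuously, but a real isotropic vector can. We therefore let the roots tend to infinity. The following inequality keeps the periods in $\Omega$ uniformly during this limit.

\begin{lemm}\label{pos}
Let $d,d'\in\Lambda_\RR$ be orthogonal, $w\in\Lambda_\CC$ and $\tau\in\CC$. Suppose that
\begin{equation}\label{two}
d^2p^2+2(w\cdot d)p+(1-\tau)w^2=0,\qquad d'^2p'^2+2(w\cdot d')p'+\tau w^2=0 .
\end{equation}
Then $x=w+pd+p'd'$ is isotropic, and $x\cdot\bar x\ge w\cdot\bar w-(|\tau|+|1-\tau|)\,|w^2|$.
\end{lemm}
\begin{proof}
The sum of the two equations is $x^2=0$. The contribution of $d$ to $x\cdot\bar x$ is the real part of $\bar p\,(2w\cdot d+pd^2)$. By \eqref{two} this number has modulus $|1-\tau||w^2|$. The same argument applies to $d'$.
\end{proof}

A \emph{limit curve} is defined like a full Lefschetz period curve, except that $\omega$ is a section of the $Q$-bundle and may leave $\Omega$ at finitely many points outside $S$, called \emph{poles}. At a pole its value must be a real isotropic line $[\nu]$. Nearby we require $\omega=[w+p\nu]$, where $p$ is meromorphic, $w$ is holomorphic and
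\begin{equation}\label{ineq}
w\cdot\bar w>|w^2| .
\end{equation}

A \emph{site} is either a pole together with its vector $\nu$, or a pair $(t,\nu)$ where $t\notin S$ is not a pole, $\nu$ is real isotropic and $\omega(t)\cdot\nu=0$. In the second case we take $w=\omega$. A \emph{system} is a finite set of sites $(t_j,\nu_j)$, with distinct $t_j$, which includes all the poles.

Given a system, choose small discs $D_j$ in which $t_j$ is the only zero of $w\cdot\nu_j$. For $\mathbf d=(d_j)$ near $\boldsymbol\nu=(\nu_j)$, form $\UU_{\mathbf d}$ by using $P_\delta$ near $S$, $P_{d_j}$ over $D_j$ and the $\Omega$-bundle elsewhere. Then $\omega$ is a section of $\UU_{\boldsymbol\nu}$. We call the system free if this section is free. Free systems exist by Lemma \ref{free}.

For a free system, the sections of $\UU_{\mathbf d}$ near $\omega$ form a ball $T_{\mathbf d}$. Suppose that each $d_j$ is a real multiple of a root, as Lemma \ref{dense} allows. By \eqref{ineq} and Lemma \ref{pos} with $\tau=p'=0$, these sections take values in $\pi_{d_j}(\Omega)$ over $D_j$. A general one is transverse to $q_{d_j}=0$, so it is a full Lefschetz period curve. We call it an \emph{approximant} of $\omega$.

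\begin{propo}\label{class}
All approximants with $\mathbf d$ sufficiently near $\boldsymbol\nu$ lie in one $\approx$-class $\operatorname{cl}(\omega)$, independent of the free system. If $\omega$ has no poles, this is the class of $\omega$.

Moreover, $\operatorname{cl}$ is locally constant in the following sense. Let $\omega_n$ be limit curves with poles only at the points $t_j$ of a system for $\omega$. Suppose that their data $(w,\nu)$ near each $t_j$ converge to those of $\omega$, and that $\omega_n\to\omega$ locally uniformly elsewhere, in the charts $P_\delta$ near $S$. Then $\operatorname{cl}(\omega_n)=\operatorname{cl}(\omega)$ for large $n$.
\end{propo}
\begin{proof}
For fixed $\mathbf d$ the approximants are equivalent, since $T_{\mathbf d}$ is connected. We change the root at one site at a time, and drop the index $j$.

\emph{Orthogonal roots.} Choose a hyperplane $H\subset\Lambda_\CC$ which contains the value of $w$ at the site and does not contain $\nu$. Adding to $w$ a small multiple of $\nu$ and shrinking $D$, we may assume that $w$ takes values in $H$. For $d$ near $\nu$ we identify $P_d$ with $\PP(H)$.

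Let $d,d'$ be orthogonal vectors near $\nu$, and let $\tau$ lie in a thin complex neighbourhood of $[0,1]$. Along $\partial D$ we have $w\cdot\nu\neq0$. So there each equation in \eqref{two} has one solution which stays bounded as $d,d'\to\nu$. Glue $D\times\PP(H)$ to the $\Omega$-bundle by $[w]\mapsto[w+pd+p'd']$.

For $d=d'=\nu$ this is the gluing of $\UU_{\boldsymbol\nu}$, whatever $\tau$ is. We apply Kodaira's theorem and use the compactness of $[0,1]$. For fixed $d,d'$ near $\nu$, the pairs consisting of $\tau$ and a section near $\omega$ then form a connected complex manifold $T$ of free sections. Its slices $\tau=0$ and $\tau=1$ are nonempty open subsets of the balls attached to $d$ and to $d'$.

Now let $d,d'$ be multiples of orthogonal roots. By Lemma \ref{pos}, all branches of $x=w+pd+p'd'$ over $D$ lie in $\Omega$. The two reflections exchange the solutions of the respective equations. The branch points are the zeros of
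$$(x\cdot d)^2=(w\cdot d)^2-(1-\tau)d^2w^2,\qquad (x\cdot d')^2=(w\cdot d')^2-\tau d'^2w^2 .$$
For general $\tau$ these are distinct irreducible quadrics in $\PP(H)$, so a general member of $T$ is a Lefschetz period curve. For $\tau=0$ the second quadric is a double hyperplane. So a general member of this slice is a period curve, and forgetting its points of order $2$ gives an approximant for $d$. The same holds for $\tau=1$ and $d'$. The period curves form the complement of an analytic subset of $T$, which is connected. Hence the two approximants are equivalent.

\emph{Arbitrary roots.} Let $O$ be a neighbourhood of $\nu$ in which the previous step applies. Choose a real isotropic $\mu\in O$ which is orthogonal to $\nu$ and not proportional to it. Then choose a real isotropic $\nu_0\in O$ with $\nu_0\cdot\mu=0$ and $\nu_0\cdot\nu\ne0$. Fix a multiple $d_0$ of a root very near $\nu_0$, and let $d$ be a multiple of a root very near $\nu$.

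Since $\mu,\nu,\nu_0$ are independent, the space $\langle d,d_0\rangle^\perp$ contains a real isotropic vector near $\mu$. Its lattice has signature $(2,18)$, and its discriminant group has at most two generators. So it contains a unimodular hyperbolic plane \cite[Cor.~1.13.5]{N1}. By Lemma \ref{dense} it contains a root with a multiple $d_1\in O$. The chain $d,d_1,d_0$ shows that every such $d$ gives the same class as $d_0$.

\emph{The remaining claims.} Add a site to a free system, and choose for it a multiple $d$ of a root. For a general approximant of the old system, the product with $d$ has simple zeros in the new disc. Composing with $\pi_d$ makes it a member of the new ball, with points of order $2$. So the class does not change. Any two free systems can be compared with a third whose sites, apart from the poles, lie over new points.

If there are no poles, take a free system with simple zeros. Then $\omega$ itself lies in $T_{\mathbf d}$ as a period curve with points of order $2$.

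Finally, enlarge the system in the last assertion to a free one. Then $\omega_n$ is a free section of some $\UU_{\boldsymbol\nu_n}$ with $\boldsymbol\nu_n\to\boldsymbol\nu$. The zeros of $w_n\cdot\nu_{n,j}$ in the discs $D_j$ form a free system for $\omega_n$. Use the same root at all the sites in one disc. The resulting approximants of $\omega_n$ are also approximants of $\omega$.
\end{proof}

\section{Following a homotopy}
A \emph{formal curve} is defined like a Lefschetz period curve, except that the section is only required to be smooth on $\PP^1\setminus S$ and holomorphic near $S$. Its degree is defined as before. In a \emph{homotopy} of formal curves the points of $S$ move without colliding, and the section stays holomorphic on discs of fixed radius about them.

\begin{theo}\label{hprinciple}
If two full Lefschetz period curves are homotopic through formal curves, then they are $\approx$-equivalent.
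\end{theo}
\begin{proof}
Let $\varphi_s$, $s\in[0,1]$, be a smooth homotopy with branch sets $S_s$. We may assume that $\infty\in S_s$ for all $s$. By Proposition \ref{class}, it is enough to join $\varphi_0$ to $\varphi_1$ by a connected set of limit curves. All the constants below are uniform in $s$.

\emph{The equation.} Form $\UU_s$ by using $P_\delta$ over discs of small radius $\rho$ about $S_s$, and the $\Omega$-bundle elsewhere. Let $E_s$ be the vertical tangent bundle along $\varphi_s$. Give it a holomorphic structure which extends the natural one over the discs of radius $3\rho$.

By a partition of unity, choose an identification $\exp_s$ of a neighbourhood of the zero section of $E_s$ with a neighbourhood of $\varphi_s$. We take it holomorphic on each fibre, and holomorphic in all variables over these discs. For $y=\exp_s\xi$ we have
$$\dbar y=d\exp_s\bigl(\dbar\xi+A_s(t,\xi)\bigr).$$
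Here $A_s$ is smooth and supported in the complement $W_s\subset\CC$ of the $3\rho$-discs. For $s=0,1$ we have $A_s(t,0)=0$.

Forms supported in the interior of $W_s$ span $H^1(E_s)$, by Serre duality. So there is a continuous family of linear maps $\Theta_s$ from some $\CC^k$ to such forms for which $(\xi,c)\mapsto\dbar\xi-\Theta_sc$ maps $W^{1,8}\oplus\CC^k$ onto $L^8$. Let $\mathcal P_s$ be a continuous family of right inverses. Identify all the $E_s$ as smooth bundles. Let $\mathcal B$ be the closed ball of small radius in $C^{1/2}\oplus\CC^k$, where $C^{1/2}$ is the H\"older space. It is convex, and compact in the uniform topology.

\emph{Discretising a source.} Cut $\CC$ into square cells of side $h$. In each cell place $20$ disjoint discs of radius $h/100$, with centres $t_j$. Let $\chi_j$ be rescaled copies of one bump function, supported in these discs and equal to $1$ on their inner halves.

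Fix $o\in\Omega$. For $y$ near $o$, choose smoothly a lift with $y\cdot\bar y=1$ and a basis $\nu_1(y),\dots,\nu_{20}(y)$ of $y^\perp\cap\Lambda_\RR$ made of isotropic vectors. For each cell outside the $2\rho$-discs, transport these choices by a real isometry carrying $o$ to the value of $\varphi_s$ at the centre of the cell. The isometries can be chosen continuously in $s$. By reducing the structure group to a compact group, we keep them in a compact set independent of $h$.

Given $(\xi,c)\in\mathcal B$, put $y=\exp_s\xi$ and $\sigma=A_s(t,\xi)+\Theta_sc$. In each cell set $e_j=\overline{y(t_j)}$, $\nu_j=\nu_j(y(t_j))$ and
$$n_j(x)=(x\cdot e_j)\nu_j-(x\cdot\nu_j)e_j .$$
The operator $n_j$ is skew and has square zero. It defines a holomorphic vector field on $Q$ whose value at $y(t_j)$ is $\nu_j$. Let $\tilde n_j(t)\in E_s$ correspond under $d\exp_s$ to its value at $y(t)$.

In a smooth trivialisation of $E_s$ over $\CC$, the twenty vectors $\tilde n_j(t_j)$ of a cell form a uniformly nondegenerate basis. Define numbers $a_j$, functions $p_j$ and a form $\sigma_h$ by
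$$\pi\sum_j a_j\,\tilde n_j(t_j)=\int_{\rm cell}\sigma,\qquad p_j=\frac{a_j}{t-t_j},\qquad \sigma_h=-\sum_j p_j\,(\dbar\chi_j)\,\tilde n_j .$$
Here we integrate the coefficient of $d\bar t$ with respect to area. In cells which do not meet $W_s$ we put $a_j=0$.

We have $a_j=O(h^2\|\sigma\|_\infty)$ and $\int p_j\dbar\chi_j=-\pi a_j$. Moreover $\tilde n_j$ varies by $O(h^{1/2})$ on a cell. Therefore
$$\|\sigma_h-\sigma\|_\infty=O(\|\sigma\|_\infty),\qquad \int_{\rm cell}(\sigma_h-\sigma)=O(h^{5/2}\|\sigma\|_\infty).$$
As $h\to0$, any sequence of forms $(\sigma_h-\sigma)/\|\sigma\|_\infty$ thus tends weakly to zero in $L^8$. The embedding $W^{1,8}\subset C^{1/2}$ is compact, so
\begin{equation}\label{small}
\|\mathcal P_s(\sigma_h-\sigma)\|_{C^{1/2}\oplus\CC^k}\le\epsilon(h)\,\|\sigma\|_\infty,\qquad\text{where }\epsilon(h)\to0 .
\end{equation}

\emph{Fixed points.} Fix a small $h$. By \eqref{small}, the formula $\Phi_s(\xi,c)=\mathcal P_s(\sigma_h-\sigma)$ defines a continuous map $[0,1]\times\mathcal B\to\mathcal B$. For $s=0,1$ we have $\|\sigma\|_\infty=O(\|(\xi,c)\|)$, so by \eqref{small} the only fixed point is $0$. The continuation theorem of Leray--Schauder and Browder \cite{Br} gives a connected set of triples $(s,\xi,c)$, with $\Phi_s(\xi,c)=(\xi,c)$, which meets both $s=0$ and $s=1$.

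At a fixed point we have $\dbar\xi+A_s(t,\xi)=\sigma_h$. Since $n_j^2=0$, this says that
$$\omega=y+\sum_j\chi_j\,p_j\,n_j(y)$$
is a holomorphic section of the $Q$-bundle away from $S_s$ and the $t_j$. Near $S_s$ it is a small perturbation of $\varphi_s$ in $P_\delta$, so it has simple branch points. Outside the inner discs it is within $O(h)$ of $y$, so it lies in $\Omega$.

On an inner disc $y$ is holomorphic. Normalising by $y\cdot e_j=1$, we get
$$\omega=w+p_j\nu_j,\qquad w=y-p_j\,(y\cdot\nu_j)\,e_j .$$
Since $y(t_j)\cdot\nu_j=0$, the vector $w$ is holomorphic. By the maximum principle it is within $O(h)$ of $y$, so it satisfies \eqref{ineq}. By Lemma \ref{pos}, $\omega$ is a limit curve.

This curve depends continuously on the fixed point, in the sense of Proposition \ref{class}. So $\operatorname{cl}(\omega)$ is constant on our connected set. At the two ends $\omega$ equals $\varphi_0$ and $\varphi_1$.
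\end{proof}

\section{Connecting the threefolds}
A base point and a geometric basis of loops attach to a formal curve a word in reflections with product $1$. Moving the branch points changes the word by \emph{Hurwitz moves} $(s,s')\leftrightarrow(ss's,s)$.

\begin{lemm}\label{top}
If two formal curves have Hurwitz equivalent words, their degrees have the same parity. If the degrees are equal, the curves are homotopic.
\end{lemm}
\begin{proof}
An isotopy of $\PP^1$ identifies the branch sets and the local systems. A germ at a branch point is an arc in $\pi_\delta(\Omega)$ transverse to the connected divisor $q_\delta=0$, together with a square root of $q_\delta$. These germs form a path connected space, since a full rotation of the normal direction exchanges the square roots. So after a homotopy the two sections agree near $S$.

The space $\Omega$ is simply connected, and $\Gamma$ acts trivially on $\pi_2(\Omega)=\ZZ$. Hence the only obstruction to a further homotopy is one integer. The generator of $\pi_2(\Omega)$ is a conic, so up to sign this integer is half the difference of the degrees.
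\end{proof}

Let $G$ be the group of words in reflections modulo Hurwitz moves and the insertion or deletion of pairs $(s,s)$. By Proposition \ref{kernel} in the Appendix, the kernel of $G\to\Gamma$ has order at most $2$.

\begin{lemm}\label{even}
The word of a formal curve is trivial in $G$ if and only if the degree is even.
\end{lemm}
\begin{proof}
Any pair $(s_\delta,s_\delta)$ can be inserted without changing the degree. Indeed, deform the section so that on a small disc it is holomorphic and crosses $\delta^\perp$, and then perturb it in $P_\delta$. Suppose that the word is trivial in $G$. Instead of deleting pairs, move them to the end of the word. So after insertions the word is Hurwitz equivalent to a product of pairs. Comparing with a constant curve with inserted pairs, Lemma \ref{top} shows that the degree is even.

A Lefschetz pencil of quartic surfaces has degree $1$, so its word is the nontrivial element of the kernel. Suppose that a curve of even degree also had this word in $G$. Its connected sum with the pencil would have odd degree and trivial word, a contradiction.
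\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{first} replaces $X$ by a fibration whose fibres have at worst rational double points. The Kuranishi family of such a fibre has smooth base and total space, and its general singular member has one node. So a general translate of the classifying arc is Lefschetz. Applying Proposition \ref{first} again, we may assume that $X$ is Lefschetz.

A Calabi--Yau fibration with only rational double points is never isotrivial. Otherwise its Hodge bundle would become flat after base change and simultaneous resolution, whereas it has degree $2$. This also shows that the last assertion of the theorem follows from the first.

Let $X,X'$ be two Calabi--Yau threefolds with Lefschetz fibrations, and let $u,u'$ be their words. By Lemma \ref{even} both are trivial in $G$. So a finite sequence of Hurwitz moves, insertions and deletions turns $u$ into $u'$. By Proposition \ref{first} we may replace the words by $uP$ and $u'P'$, of the same arbitrarily large length. Here $P$ and $P'$ are products of pairs, and each contains a fixed list of pairs generating $\Gamma$.

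We claim that these words are Hurwitz equivalent. A pair can be moved past any letter without changing either. It can also be conjugated by any other letter. Since $\Gamma$ is transitive on roots, a pair outside the generating list can thus be turned into any pair, in any position. Using these spare pairs for the insertions, and keeping the deleted pairs as spares, we turn $u$ into $u'$. Next we turn some spares into the generating list of $P'$. Finally we use that list to adjust all the other pairs. This proves the claim.

Both period curves are now full and have degree $2$. They are homotopic by Lemma \ref{top}. Theorem \ref{hprinciple} and Proposition \ref{real} give $X\sim X'$.

It remains to take for $X'$ a general intersection of divisors of bidegrees $(1,1)$ and $(1,4)$ in $\PP^1\times\PP^4$. It has a Lefschetz fibration in quartic surfaces, and it is a small resolution of a quintic with $16$ nodes.
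\end{proof}

\section{Examples}\label{examples}
\begin{ex}
Suppose that the contracted germ is pulled back from a family with smooth base and total space, in which the surfaces with worse than rational double points occur in codimension at least $2$. A general translate of the classifying arc shows that the fibre is tame. This covers all fibres of a fibration in hyperplane sections of a smooth anticanonically embedded Fano threefold, however singular they are.

It also covers a reduced fibre consisting of two smooth rational surfaces which meet transversally along a smooth anticanonical curve, provided that it contains two disjoint $(-1)$-curves. Contract these curves. We get a normal crossing surface $F$ whose sheaf $T^1$ has degree $2$ on the elliptic double curve. So $T^1$ is globally generated and $H^1(T^1)=0$. Also $H^2(T_F)=0$, by duality, because the components carry no $1$-forms (cf.~\cite{F1}). Hence the Kuranishi family has smooth base and total space. The double curve survives only in codimension $2$, and the other members have at worst $A_n$ points.
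\end{ex}

\begin{ex}
The general Calabi--Yau Weierstrass model over the Hirzebruch surface $\mathbb F_{12}$ has a curve of $E_8$ singularities. Its crepant resolution has Hodge numbers $(11,491)$. The ruling gives a K3 fibration whose fibres have at worst rational double points. So this threefold is joined to the quintic without contracting any of its divisors.
\end{ex}

\begin{ex}
Let $M$ be any Fano threefold with $-K_M$ very ample, and let $X\to M$ be a double cover branched along a smooth member of $|-2K_M|$. Specialise the branch divisor to $b^2=4ac$, for general anticanonical sections $a,b,c$. The cover acquires nodes. It has the small resolution $\{as^2+bst+ct^2=0\}\subset\PP^1\times M$, which is a Lefschetz K3 fibration. Hence $X$ is equivalent to the quintic, even when it has Picard number $1$ and so no fibration.
\end{ex}

\begin{rema}
The relation $\sim$ preserves the fundamental group. The symmetric determinantal threefold in $\PP^9$ of \cite{KK} has an unramified double cover. So the divisorial contraction leading to it in that cascade cannot be replaced by conifold transitions.
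\end{rema}

\appendix
\section{A note on the reflections of the K3 lattice}
For an even lattice $M$, let $G(M)$ be the group with generators $g_\delta=g_{-\delta}$ indexed by the roots, and relations
$$g_\delta^2=1,\qquad g_\delta\, g_r\, g_\delta=g_{s_\delta(r)} .$$
Thus $G=G(\Lambda)$. The kernel $K(M)$ of $G(M)\to O(M)$ is central.

\begin{propo}\label{kernel}
The group $K(\Lambda)$ has order at most $2$.
\end{propo}

Join two primitive isotropic vectors of $\Lambda$ by an edge if their product is $1$, and fill in all triangles.

\begin{lemm}\label{complex}
This complex is connected and simply connected.
\end{lemm}
\begin{proof}
Call a tuple of at most four vertices \emph{good} if it is a basis of a primitive nondegenerate sublattice $M$ with indefinite complement. By \cite[Cor.~1.13.5]{N1}, we then have $M^\perp=U\oplus N$, where $U$ is a hyperbolic plane with standard basis $x,y$. Choose $z\in U^\perp$ having product $1$ with all members of the tuple. For each $v\in N$ the vector
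$$f(v)=z+v+x-\tfrac12(z+v)^2\,y$$
is a common neighbour of the tuple.

For a tuple of at most three vertices we can put $f(v)$ in general position. Let at most $1000$ primitive sublattices $Z$ of rank at most $3$ be given, and let $Z'$ be the saturation of $Z+\ZZ y$. The map $v\mapsto f(v)\bmod Z'$ is affine, of rank at least $13$ modulo every prime. Count points in boxes of side $B$, where only primes of size $O(B)$ matter. The $v$ for which $f(v)$ is imprimitive in some $\Lambda/Z'$ have upper density at most $1000\sum_p p^{-13}<1$.

Let also finitely many vectors $u\notin M$ be given. Choose $U$ so that none of them is in the span of $M$ and $y$. Then each $f(v)\cdot u$ is a nonconstant polynomial. So there is a common neighbour $f$ which is primitive modulo each $Z$ and has all $|f\cdot u|>4$. We call it \emph{general}. Below, the $Z$ are the saturated spans of triples of vertices chosen earlier, and the $u$ are the earlier vertices outside $M$.

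Let $e_0,\dots,e_k$ be a path with $k\le5$. Choose a general vertex $o$, using the empty tuple. The triples $(o,e_i,e_{i+1})$ are good. Choose successively general common neighbours $f_i$ of them.

The quadruple $(o,e_i,f_{i-1},f_i)$ spans a primitive sublattice. Put $a=o\cdot e_i$ and $b=f_{i-1}\cdot f_i$. Taking differences and sums, we see that its form is rationally
$$\langle-2a\rangle\oplus\langle-2b\rangle\oplus\begin{pmatrix}2a&4\\4&2b\end{pmatrix}.$$
Since $|a|,|b|>4$, the signature is $(2,2)$ for every choice of signs. So the quadruple is good, and a common neighbour fills the square $o,f_{i-1},e_i,f_i$.

The path is therefore homotopic to $e_0,f_0,o,f_{k-1},e_k$, which has length $4$. This reduces every loop to one of length at most $4$. For such a loop the last square is filled in the same way. Finally, a general $o$ forms good pairs with any two given vertices, which proves connectedness.
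\end{proof}

Write $\Lambda=U\oplus L$, where $L$ is unimodular of signature $(2,18)$, and let $e\in U$ be primitive isotropic. Let $O^+(L)$ be the subgroup preserving the orientation of positive planes.

\begin{lemm}\label{reduce}
The map $K(L)\to K(\Lambda)$ is surjective.
\end{lemm}
\begin{proof}
Let $H\subset G$ be generated by the $g_\delta$ with $\delta\cdot e=0$. The set $G/H$ maps onto the vertices of the complex. A point over a vertex $e_1$ is fixed by every $g_\delta$ with $\delta\cdot e_1=0$. If $e_1\cdot e_2=1$, the reflection in $e_1-e_2$ exchanges the two vertices, and we lift the edge using $g_{e_1-e_2}$. Around a triangle $e_1,e_2,e_3$ the product of these elements is $g_{e_2-e_3}$, which fixes the points over $e_1$. So we get a covering of the complex, on which $G$ acts.

Each $g_\delta$ fixes a vertex in every component of the covering. Thus $G$ preserves the components, and by transitivity there is only one. By Lemma \ref{complex} the covering has one sheet. This means that $K(\Lambda)\subset H$.

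For a root $r\in L$ put $t_r=g_{r+e}\,g_r$. It maps to the Eichler transvection associated with $e$ and $r$. Since $g_{r+ne}=t_r^ng_r$, the group $H$ is generated by the $t_r$ and the image of $G(L)$.

Now $L$ is the Milnor lattice of $x^2+y^3+z^{11}$. Its Thom--Sebastiani basis $r_1,\dots,r_{20}$ consists of roots with mutual products $0$ or $\pm1$. By \cite{Eb}, their reflections generate $O^+(L)$ and act transitively on the roots. In particular $\Gamma_e=L\rtimes O^+(L)$ is generated by the reflections in the $r_i$ and $r_i+e$.

If $r_i\cdot r_j=0$, then $t_{r_i}$ and $t_{r_j}$ commute. If $r_i\cdot r_j=\pm1$, the $g_\delta$ with $\delta\in\langle r_i,r_j,e\rangle$ generate a quotient of the Coxeter group $\widetilde A_2$. That Coxeter group acts faithfully on $\Lambda$. So again $t_{r_i}$ and $t_{r_j}$ commute, and $t_{s_{r_i}(r_j)}=t_{r_j}t_{r_i}^{\pm1}$.

Hence the $t_{r_i}$ generate a group $T$ which maps isomorphically onto the group $L$ of transvections. It is normalised by the $g_{r_i}$, so it contains every $t_r$. An element of $K(\Lambda)$ can therefore be written as $tg$ with $t\in T$ and $g\in G(L)$. Its action on $e^\perp/e$ shows that $g\in K(L)$, and then $t=1$.
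\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}]
We find generators of $K(L)$ using elliptic K3 surfaces. Let $V$ be the set of pairs
$$(\alpha,\beta)\in H^0(\PP^1,-4K_{\PP^1})\oplus H^0(\PP^1,-6K_{\PP^1})$$
for which the Weierstrass surface $y^2=x^3+\alpha(z)x+\beta(z)$ is smooth. It is the complement of an irreducible hypersurface, whose meridians have reflection monodromy. By the Zariski--van Kampen theorem, $\pi_1(V)$ is generated by meridians, with relations expressing generators as conjugates of generators. These relations hold for the corresponding $g_\delta$. So the monodromy lifts to a homomorphism $\psi\colon\pi_1(V)\to G(L)$.

Let $\mathcal D$ be the contractible period domain of $L$, and $\mathcal D^\circ$ the complement of the hyperplanes $\delta^\perp$. By the Torelli theorem, the $O^+(L)$-covering $\widetilde V$ of marked surfaces is a principal bundle over $\mathcal D^\circ$ with group $PGL_2\times\CC^*$. In particular $\widetilde V$ is connected, so all roots are vanishing cycles and $\psi$ is surjective. Hence $K(L)=\psi(\pi_1(\widetilde V))$.

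The group $\pi_1(\mathcal D^\circ)$ is normally generated by loops around the $\delta^\perp$. These come from squares of meridians, which $\psi$ kills. So $K(L)$ is generated by the images $c$ and $c'$ of the generators of $\pi_1(\CC^*)=\ZZ$ and $\pi_1(PGL_2)=\ZZ/2$.

We show that $c'$ is trivial in $G$. Take a base point $(0,\beta)\in V$ fixed by a Klein four-group in $PGL_2$. This group acts symplectically on the surface. Paths in $PGL_2$ from $1$ to two of its generators give loops in $V$. Their commutator maps to $c'$, because the lifts of the generators to $SL_2$ anticommute. So in $G$ the element $c'$ is the commutator $[a,b]$ of lifts of two distinct commuting symplectic involutions.

The symplectic action of a finite abelian group on $\Lambda$ is unique up to conjugacy in $O(\Lambda)=\Gamma\times\{\pm1\}$ \cite[Thm.~4.7]{N2}. So this central commutator is the same for every such pair. The group $(\ZZ/2)^3$ acts symplectically on a Kummer surface. For a basis $a,b,b'$ of it we obtain $c'=[a,bb']=[a,b][a,b']=c'^2$. Thus $c'=1$ in $G$.

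It remains to show that $c^2=1$ in $G$. The punctured affine cone over $\mathcal D$ has fundamental group $\ZZ$. The lifts of $O^+(L)$ to its universal cover form a central extension by $\ZZ$, in which every reflection has a unique lift of order $2$. So $G(L)$ maps to this extension, and we get a homomorphism $\ell\colon K(L)\to\ZZ$. The period vector of $dx\wedge dz/y$ turns once along the loop in $\CC^*$, so $\ell(c)=\pm1$.

Let $\iota\in O(L)\setminus O^+(L)$. The map $v\mapsto\iota(\bar v)$ preserves the cone and reverses the generator of its fundamental group. Hence the automorphism $g_r\mapsto g_{\iota r}$ changes the sign of $\ell$, and sends $c$ to $c^{-1}$ or $c^{-1}c'$. On the other hand $(-1_U)\oplus\iota$ lies in $\Gamma$. So this automorphism becomes inner in $G$, where it fixes the central element $c$. Therefore $c=c^{-1}$ in $G$, and Lemma \ref{reduce} completes the proof.
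\end{proof}

\end{document}
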